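# Deterministic One-Pass Clustering in Metric Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A dataset that arrives as a stream has to be summarized while it is read. For $k$-median and $k$-means in a general metric space, randomized algorithms do this at a constant-factor loss. The best deterministic guarantee known to us dates from 2000 and loses a factor $2^{O(1/\varepsilon)}$ with memory $n^{\varepsilon}$. We determine the optimal deterministic guarantee. For $n$ points and memory $S\ge ck\log^{12}n$, the best ratio for $k$-median is $\Theta(1+\log(n/k)/\log(S/k))$, and the best ratio for $k$-means is its square. The algorithm pools local solutions and reduces them, but it carries no weights between reductions and tests its candidates on later data. It makes one pass, runs in polynomial time, and needs no bound on the aspect ratio. The lower bound holds even when many passes are allowed.

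## 1. Introduction

Many datasets are too large to be kept in memory and can be read only once. A natural way to cluster such data has two steps:

(i) Local solution: each block of the data is replaced by $k$ weighted centers.

(ii) Aggregation: the centers of several blocks are pooled and reduced to $k$ weighted centers.

When memory is small, step (ii) has to be repeated over several levels. Guha et al. (2000) showed that each level loses at most a constant factor. With room for $S$ points, their deterministic algorithm for $k$-median has ratio $2^{O(\log(n/k)/\log(S/k))}$. For $S=k\,\mathrm{polylog}\,n$ this is $n^{O(1/\log\log n)}$.

Charikar et al. (2003) obtained a constant ratio with polylogarithmic memory per center by using randomness. To our knowledge, the deterministic bound has not been improved. This leaves a basic question: *how accurately can a deterministic algorithm cluster a metric data stream with a given amount of memory?*

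In this paper we answer the question, up to a constant factor, for all $S\ge ck\log^{12}n$, where $c$ is an absolute constant. The optimal ratio for $k$-median is
$$
\Theta\Big(1+\frac{\log(n/k)}{\log(S/k)}\Big).
$$
Memory $kn^{\varepsilon}$ therefore gives ratio $O(1/\varepsilon)$, and memory $k\,\mathrm{polylog}\,n$ gives $O(\log n/\log\log n)$. Both bounds are exponentially smaller than the earlier ones.

Our study is motivated in part by the reduction approach of Zhang and Chen (2020) to the distributed learning of mixtures. They pool local mixing distributions and approximate the pool by a distribution of low order in a transportation divergence. They observe that the target weights may be left free, so that only the support has to be found. Our final reduction has the same form. Our intermediate reductions return supports without weights, and mass is assigned only to centers that are kept.

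Section 2 reviews earlier work, and Section 3 defines the problem. Section 4 explains why repeated reduction fails and how we change it. The algorithm is given in Section 5, and its guarantee and the matching lower bound in Section 6. Section 7 concludes. All proofs are in the appendix.

## 2. Related Work

### 2.1 Hierarchical Split-and-Conquer

The hierarchy of Guha et al. (2000) treats the weighted output of one level as the data of the next. Bhattacharya et al. (2024) instead restrict the centers to a pool and evaluate them on the original points. Costa and Farokhnejad (2025) use such restricted clustering to make the loss per level additive. They obtain a deterministic $O(\log(n/k))$-approximation in $\tilde O(nk)$ time.

We borrow the principle of evaluating on original points. Their algorithm, however, returns to the points of a block after the candidates for that block are known. A one-pass algorithm has discarded those points by then.

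### 2.2 Randomized Streaming Algorithms

Meyerson (2001) opens an arriving point as a center with probability proportional to its distance from the current centers. Charikar et al. (2003) and Braverman et al. (2011) build on this rule to obtain constant ratios with $O(k\log^2 n)$ and $O(k\log n)$ stored points, respectively.

The rule works because a random point of a cluster is usually close to its center. Our algorithm has the same outer form, and its main component is a deterministic substitute for the random draw.

### 2.3 Other Approaches

**Euclidean data.** Cohen-Addad et al. (2023) construct deterministic coresets, and Guo et al. (2026) give adversarially robust algorithms for dynamic streams. Both concern points in $\mathbb R^d$, where all possible centers are known in advance. In a general metric space, nothing is known about a point until it arrives.

**Query lower bounds.** Chang (2015) proved that a deterministic algorithm for 1-median with $O(n^{1+\varepsilon})$ distance queries has ratio $\Omega(1/\varepsilon)$. Bateni et al. (2023) and Costa and Farokhnejad (2025) use related adversaries for general $k$. For streams with $S\ge\max\{k,\log n\}$, the latter bound gives $\Omega(\log n/\log S)$. We run the same kind of adversary on $k$ interleaved instances, which replaces $n$ and $S$ by $n/k$ and $S/k$.

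## 3. Background

Let $(\Theta,d)$ be a metric space and let $z\ge1$. We identify the points read so far with their counting measure $\mu$. Repetitions are allowed. Logarithms are to base 2.

**Definition 1 (Transportation distance and clustering cost).** For finitely supported measures $\mu,\nu$ of equal mass and a finite nonempty set $C\subseteq\Theta$, let
$$
\mathcal T_z(\mu,\nu)=\min_{\pi}\Big\{\sum_{x,y}\pi_{xy}\,d(x,y)^z\Big\}^{1/z},
\qquad
\mathcal J_z(\mu,C)=\Big\{\sum_x\mu(x)\,d(x,C)^z\Big\}^{1/z},
$$
where $\pi$ ranges over plans with marginals $\mu$ and $\nu$. Write $\mathrm{opt}_z(\mu)=\inf_{|C|\le k}\mathcal J_z(\mu,C)$.

An algorithm has *ratio* $A$ if it always returns at most $k$ centers with $\mathcal J_z(\mu,C)\le A\,\mathrm{opt}_z(\mu)$. The case $z=1$ is $k$-median. For $z=2$, ratio $A$ means ratio $A^2$ for the usual $k$-means objective.

When the weights of $\nu$ are free, an optimal plan sends each point to its nearest center. Hence
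$$
\min\{\mathcal T_z(\mu,\nu):\operatorname{supp}\nu\subseteq C\}=\mathcal J_z(\mu,C). \tag{1}
$$
This identity is classical in quantization (Graf and Luschgy, 2000), and it underlies the reduction algorithm of Zhang and Chen (2020). Minkowski's inequality also gives
$$
|\mathcal J_z(\mu,C)-\mathcal J_z(\nu,C)|\le\mathcal T_z(\mu,\nu). \tag{2}
$$

**Definition 2 (Streaming model).** Points are read in order. An algorithm may hold some of them and may ask for the distance between any two points that it holds. It has no other access to the metric. A discarded point is unavailable until it is read again.

## 4. Proposed Split-and-Conquer Approach

The direct approach reduces blocks of the data, pools the weighted results, and reduces again. Its exponential loss is real, even if every reduction is exact.

**Example 1 (Repeated reduction).** Let $k=z=1$ and $n=b^h$. At each of $h$ levels, replace $b$ weighted points by the one that is their best median. There are instances on which, with unfavorable ties, the ratio is at least $(3^h-1)/2-o(1)$ as $b\to\infty$.

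Appendix A.1 gives the construction. The difficulty is that each level compares displaced points with one another, so the displacement is multiplied.

By (1), a good support is all that we need. We therefore let each reduction pass on a support only, and we test its candidates against the original points that arrive *after* them. Suppose that a cluster has radius $r$ and that some candidate is within $\rho$ of its center. That candidate is within $\rho+r$ of every later member of the cluster. Any candidate that passes the same test for one member is within $\rho+2r$ of the center. The loss per level is thus additive.

Two obstacles remain. First, we cannot record which candidates were close to which points. We resolve this with a small family of counters. Second, a cluster may appear in a short burst or be spread thinly over a long stretch. We resolve this by reducing over windows of all dyadic lengths, in the manner of Bentley and Saxe (1980).

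## 5. Algorithm for Proposed Approach

Let $n\ge\max\{k,2\}$ bound the length of the stream. Let $\Lambda$ be the smallest power of two that is at least $\log n+1$. The algorithm has one tuning parameter, a power of two $B\ge2\Lambda$. Put
$$
q=2\Lambda B,\qquad L=4\Lambda^2q,
$$
and let $K=2^\lambda$ be the smallest power of two with $K\ge8\Lambda^2Lk$.

If $K>n$, we store the whole stream and set $h=0$. Otherwise let $h=\lfloor\log_B(n/K)\rfloor$. In that case $\lambda+1\le\Lambda$ and $h+1\le\Lambda$.

### 5.1 Reducing a Pool

Candidates are named by labels, and each arriving point is described by the set of labels of the candidates near it. The next lemma selects a small part of the pool that serves almost every point served by a given small set of candidates. Its proof uses two-point sampling (Chor and Goldreich, 1989).

**Lemma 3 (Selection).** *Let $m\ge q$ be a power of two and let $\theta>0$. There is a deterministic procedure that reads subsets $A_1,\dots,A_w$ of a set of $m$ labels, keeps at most $m(q+1)$ counters, and returns a set $P$ of at most $m/q+Lw/\theta$ labels. For every set $U$ of labels,*
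$$
\#\{t:\ A_t\cap U\ne\emptyset,\ A_t\cap P=\emptyset\}\le\frac{qw}{L}+\theta|U|.
$$

### 5.2 Towers

A *tower* with radius $r$ receives a subsequence of the stream and numbers its points $1,2,\dots$.

For $0\le j\le h$, a *window of level $j$* is an interval of positions $((u-1)w,uw]$, where $u\ge1$ is an integer and $w=2^iB^j$ with $0\le i\le\lambda$. A *node* is a pair $v=(j,I)$, where $I$ is a window of level $j$. Its *children* are the nodes $(j-1,I')$ with $I'\subseteq I$.

When $I$ ends, the node outputs a set $F(v)$ of points from $I$ with
$$
|F(v)|\le2|I|/B^j. \tag{3}
$$
At level 0, $F(v)$ consists of all points of $I$. A node of level $j\ge1$ works as follows.

1. It keeps a pool of candidates. Whenever a child ends, the child's output joins the pool under new labels.
2. When a point $x$ of $I$ arrives, the node forms the set $A(x)$ of labels of the current candidates within distance $2jr$ of $x$. It passes $A(x)$ to the procedure of Lemma 3, with $m=q|I|/B^j$ and $\theta=LB^j$.
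3. When $I$ ends, the node outputs the candidates whose labels lie in $P$, and it frees its memory.

At each position, all open nodes first process the point. The nodes that end there are then closed in increasing order of level.

The children have at most $\Lambda$ different lengths, so the pool receives at most $2\Lambda|I|/B^{j-1}=m$ candidates. Lemma 3 then gives (3) by induction on $j$.

The tower *releases* the output of each level-$j$ node whose window lies within the first $KB^{j+1}$ positions. In particular, each of its first $KB$ points is released on arrival.

**Lemma 4 (Tower).** *Suppose that a tower has received $T$ points, where $K\le T\le n$. Suppose that each was farther than $(2h+2)r$ from all points released before its arrival. Then for every $C\subseteq\Theta$ with $|C|\le k$, at most $T/2$ of these points are within distance $r$ of $C$.*

Thus, if the released points keep failing to cover new arrivals, every solution must pay for half of those arrivals.

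### 5.3 Combining the Scales

We maintain a set $Y$ of centers and a measure $\nu$ on $Y$. The first point $x_1$ becomes a center of weight one, and we put $g(x_1)=\infty$. Each later point $x$ is processed as follows.

1. Compute its *gap* $g(x)=d(x,Y)$. If the gap is positive, the *scale* of $x$ is the number $R\in\{2^i:i\in\mathbb Z\}$ with $R\le g(x)<2R$.
2. If $x$ has a scale $R$ that is not retired, pass it to the tower of scale $R$, whose radius is $r=R/(2h+3)$. Newly released points join $Y$ with weight zero.
3. Add one to the weight of a center nearest to $x$.
4. Let $R^*$ be the largest power of two such that at least $k+1$ points so far have gap at least $R^*$. If there is none, let $R^*=0$. *Retire* every scale $R\le R^*/(8n^3)$: delete its tower, remove its centers from $Y$, and move their weights to the nearest remaining centers.

Step 4 removes the dependence on the aspect ratio. It is a variant of the doubling method of Charikar et al. (1997).

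When $k$ centers are requested, we reduce $\nu$. That is, we return a set $\hat C\subseteq\operatorname{supp}\nu$ of at most $k$ points that minimizes $\mathcal J_z(\nu,\cdot)$ among such sets up to a factor $\alpha$.

Exhaustive search gives $\alpha=1$. Swap-based local search gives $\alpha=O(z)$ in polynomial time; see Arya et al. (2004) for $z=1$ and Gupta and Tangwongsan (2008) for general $z$. Both methods need only $O(|Y|)$ additional memory.

## 6. Approximation Properties of the Reduction

We consider algorithms in the model of Definition 2 under the following conditions.

**C1.** The stream has at most $n$ points, and $n$ is known.

**C2.** The algorithm is deterministic.

**C3.** It holds at most $S$ points at any time, including the point being read.

Our upper bounds also use at most $S$ words, each holding a distance or an integer of $O(\log n)$ bits. The lower bound allows unlimited memory for everything except points.

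**Theorem 5 (Accuracy of the pooled measure).** *The algorithm of Section 5 uses $O(kB^3\log^9n)$ points and words. It maintains $\nu$ in total time $nkB^3\,\mathrm{polylog}\,n$. At every moment, and for all $z\ge1$ simultaneously,*
$$
\mathcal T_z(\mu,\nu)\le(8h+13)\,\mathrm{opt}_z(\mu),\qquad\text{where } h\le\frac{\log(n/k)}{\log B}.
$$

The proof is in Appendix A.4. The final reduction costs only a further factor $O(\alpha)$.

**Theorem 6 (Upper bound).** *There is an absolute constant $c$ such that, for every $S\ge ck\log^{12}n$, a one-pass algorithm satisfying C1–C3 has ratio*
$$
O\Big(\alpha\Big\{1+\frac{\log(n/k)}{\log(S/k)}\Big\}\Big).
$$

The next result shows that this order cannot be improved.

**Theorem 7 (Lower bound).** *Let $N=\lfloor n/k\rfloor$. Consider an algorithm that satisfies C1–C3, makes $p$ passes over the stream, and outputs at most $k$ of its points. Put*
$$
D=\max\{pS/k,\ \log N,\ 2\},\qquad \ell=\Big\lfloor\frac{\log N}{(2z+7)\log D}\Big\rfloor .
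$$
*If $\ell\ge1$, there is an instance with distances in $\{0,1,\dots,\ell\}$ on which its ratio is at least $\ell/2$. This holds even against solutions whose centers are points of the stream.*

The two theorems, proved in Appendices A.5 and A.6, together give the following answer.

**Corollary 8 (Optimal trade-off).** *Fix $z\ge1$ and let $S\ge ck\log^{12}n$. The best ratio of a deterministic one-pass algorithm is $\Theta(1+\log(n/k)/\log(S/k))$. The same holds if $(S/k)^{O(1)}$ passes are allowed.*

## 7. Discussion and Concluding Remarks

Pooling and reduction achieve the optimal deterministic accuracy on a stream once the intermediate weights are dropped and the candidates are tested on later points. Since the algorithm uses no randomness, its guarantee also holds when each point is chosen with full knowledge of the current state.

Several questions remain. We have not optimized the exponent 12, and we do not determine the optimal ratio for $k\le S<ck\log^{12}n$. The leading constant is also open. Our results concern worst-case guarantees, and we have not evaluated the algorithm numerically.

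## Appendix A. Proofs

### A.1 Example 1: Technical Details

We build weighted graphs $X_j$ and use their shortest-path metrics. The graph $X_j$ has $b^j$ data points, a base vertex $o$, and a marked data point $u_j$ at distance $3^j$ from $o$. The graph $X_0$ is one edge of length 1 from $o$ to $u_0$.

To form $X_{j+1}$, take $b$ copies of $X_j$ and identify the base vertices of the first $b-1$. Join the marked point of the last copy to the other marked points by edges of length $2\cdot3^j$, and call it $u_{j+1}$.

Distances within a copy do not change. Indeed, the last copy is attached at one vertex. Each other copy is attached at two vertices, and every outside path between them is longer than $3^j$.

The $b$ marked points have equal weights and mutual distances $2\cdot3^j$, so $u_{j+1}$ is a best median of them. The hierarchy may therefore return $u_h$.

In $X_h$, a fraction $(1-1/b)^h$ of the data points are at distance 1 from $o$, and all are within $2\cdot3^h$ of $o$. As $b\to\infty$, the mean distance to $u_h$ is at least $3^h-1-o(1)$. The mean distance to a data point adjacent to $o$ is at most $2+o(1)$. ∎

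### A.2 Proof of Lemma 3

Identify the labels with the field $\mathbb F_m$, and fix a surjective $\mathbb F_2$-linear map $\psi:\mathbb F_m\to\mathbb F_2^{\log q}$. For $a\ne0$ and $b\in\mathbb F_2^{\log q}$, define the *bucket*
$$
E_{a,b}=\{y\in\mathbb F_m:\psi(ay)=b\}.
$$
There are $(m-1)q$ buckets, each with $m/q$ labels.

Choose $(a,b)$ uniformly. Each label lies in $E_{a,b}$ with probability $1/q$. Two distinct labels both lie in it with probability
$$
\frac1q\cdot\frac{m/q-1}{m-1}\le\frac1{q^2}.
$$
For a set $A$ of $L$ labels, $|A\cap E_{a,b}|$ therefore has mean $L/q$ and variance at most $L/q$. By Chebyshev's inequality, at most a fraction $q/L$ of the buckets miss $A$.

The procedure keeps one counter for each label and one for each bucket.

- If $|A_t|<L$, call $A_t$ *small* and increment the counter of each of its labels.
- Otherwise call $A_t$ *large*, take its first $L$ labels, and increment the counter of each bucket that meets them.

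At the end, let $P$ consist of a bucket with the largest counter together with all labels whose counters exceed $\theta$.

The label counters sum to at most $Lw$, so $|P|\le m/q+Lw/\theta$. By averaging over the buckets, the chosen bucket misses at most $qw/L$ large sets. A small set that meets $U$ and misses $P$ contains a label of $U\setminus P$. Each such label lies in at most $\theta$ small sets. Adding the two bounds proves the claim.

Each set is processed with $O(mL)$ field operations. ∎

### A.3 Proof of Lemma 4

Call a position an *inlier* if its point is within $r$ of $C$. Assign each inlier to one center $o\in C$ within distance $r$ of it. Say that a node $v$ of level $j$ *catches* $o$ if
$$
d(o,F(v))\le(2j+1)r.
$$
Define $s$ by $KB^s\le T<KB^{s+1}$. Then $0\le s\le h$, and the output of every level-$s$ node that has ended has been released.

**Step 1: Decomposing a prefix.** Let $a=0$ and $e\ge1$, or let $(a,e]$ be a nonempty initial segment of a level-$(j+1)$ window $I$. We claim that $(a,e]$ is a disjoint union of

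- level-$j$ windows that end before $e$, at most $\lambda$ of which are shorter than $KB^j$, and
- a *remainder* of at most $B^j$ positions.

Let $y=\lfloor(e-1-a)/B^j\rfloor$. Starting after $a$, lay down $\lfloor y/K\rfloor$ intervals of length $KB^j$. Then lay down one interval of length $2^iB^j$ for each power $2^i$ in the binary expansion of $y\bmod K$, in decreasing order.

Each length divides all earlier lengths. It also divides $a$, because either $a=0$ or the length is a power of two smaller than $|I|$. These intervals are thus windows. They cover $(a,a+yB^j]$, which proves the claim.

**Step 2: Charging nodes to a center.** Fix a center $o$ with at least one inlier. We charge to $o$ certain nodes, none of which catches $o$.

Let $e$ be the last inlier of $o$. No level-$s$ node that ends before $e$ catches $o$. Otherwise the point at position $e$ would be within $(2s+2)r\le(2h+2)r$ of a point released earlier. Decompose $(0,e]$ at level $s$ by Step 1, and charge the resulting nodes to $o$.

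Now let $v=(j,I)$ be charged to $o$, with $j\ge1$. Let $e_v$ be the first position at which a child of $v$ that catches $o$ ends. If there is no such child, let $e_v$ be the last position of $I$. Decompose the part of $I$ up to $e_v$ at level $j-1$, and charge the resulting children to $o$. They end before $e_v$, so they do not catch $o$. Call the inliers of $o$ in $I$ after $e_v$ *late for $v$*.

A level-0 node that contains an inlier of $o$ catches $o$, so charged level-0 nodes contain none. Consequently, every inlier of $o$ either lies in one of the remainders or is late for a node charged to $o$.

**Step 3: Counting charged nodes.** Let $p_j$ be the number of level-$j$ nodes charged to $o$, and put $t_j=T/(KB^j)$. Their windows are disjoint subsets of $(0,T]$, so at most $t_j$ of them have full length $KB^j$. By Step 1,
$$
p_s\le t_s+\lambda,\qquad p_j\le t_j+\lambda p_{j+1}\quad(j<s).
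$$
Since $t_s\ge1$ and $\lambda+1\le\Lambda$, we have $p_s\le\Lambda t_s$. If $p_{j+1}\le\Lambda t_{j+1}$, then $B\ge2\Lambda$ and $\Lambda\ge2$ give
$$
p_j\le t_j(1+\Lambda^2/B)\le\Lambda t_j .
$$
Hence
$$
p_jB^j\le\Lambda T/K\qquad(0\le j\le s). \tag{4}
$$

**Step 4: Counting late inliers.** Fix a node $v=(j,I)$ with $j\ge1$ that is charged to $k_v\ge1$ centers. For each such center $o$ that has a late inlier, a child of $v$ supplied a candidate $y_o$ with $d(o,y_o)\le(2j-1)r$. This candidate joined the pool before any late inlier of $o$ arrived. Let $U$ be the set of labels of these candidates, so that $|U|\le k_v$.

Let $x$ be the point at a late inlier of $o$. Then $d(x,y_o)\le2jr$, so $A(x)$ meets $U$.

On the other hand, $A(x)$ misses the set $P$ selected by $v$. Otherwise $F(v)$ would contain a point within $2jr$ of $x$, hence within $(2j+1)r$ of $o$, and $v$ would catch $o$.

By Lemma 3, the number of inliers that are late for $v$ is at most
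$$
\frac{|I|}{4\Lambda^2}+k_vLB^j. \tag{5}
$$

**Step 5: Summation.** There are at most $\Lambda$ levels, each with at most $\Lambda$ window lengths. The first terms in (5) therefore sum to at most $T/4$.

The second terms in (5) and the remainders can be summed center by center. By (4) and $B^s\le T/K$, one center contributes at most
$$
B^s+\sum_{j=1}^sp_j\,(LB^j+B^{j-1})\le\frac TK\{1+h\Lambda(L+1)\}\le\frac{2\Lambda^2L\,T}{K}\le\frac T{4k}.
$$
There are at most $k$ centers, so the number of inliers is at most $T/2$. ∎

### A.4 Proof of Theorem 5

The case $K>n$ is immediate, so assume $K\le n$. The bound on $h$ follows from $K\ge k$.

Fix a moment and a nonempty set $C$ with $|C|\le k$. Let $R^*$ denote its current value, and note that $R^*$ never decreases. Following each unit of mass from its data point to its current center defines a plan from $\mu$ to $\nu$. We bound the cost of this plan.

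**Scales that are not retired.** Let $R$ be such a scale, and let $\mathcal X_R$ be the collection of its $T$ points. If $T<K$, all of them became centers on arrival, and their assignments in step 3 cost nothing.

Suppose that $T\ge K$. No point released by this tower has been removed from $Y$. Each point of $\mathcal X_R$ was therefore at distance at least $R>(2h+2)r$ from all points released before it. By Lemma 4, at least $T/2$ points of $\mathcal X_R$ are farther than $r=R/(2h+3)$ from $C$.

Each assignment in step 3 has length less than $2R$, and
$$
T(2R)^z\le2(4h+6)^z\sum_{x\in\mathcal X_R}d(x,C)^z.
$$
Summing over these scales, the vector of assignment lengths has $\ell_z$ norm at most $(8h+12)\,\mathcal J_z(\mu,C)$. The first point and the points with gap zero cost nothing in this assignment.

**Retired scales.** If $R^*=0$, no scale is retired. Otherwise, consider the earliest $k+1$ points with gap at least $R^*$. Each is either $x_1$ or one of the first $k+1\le KB$ points of its tower. Each therefore became a center on arrival, and none has been removed.

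It follows that their mutual distances are at least $R^*$. Two of them share a nearest point of $C$, so
$$
R^*/2\le\mathcal J_z(\mu,C). \tag{6}
$$

Put $\rho=R^*/(8n^3)$. A point whose scale is now retired had an assignment of length less than $2\rho$. It remains to bound the moves in step 4.

Give each point other than $x_1$ a *parent*, namely a center nearest to it when its gap was computed. When a center is removed, follow parents from it until reaching $x_1$ or a point whose scale is not retired at that time. This takes fewer than $n$ steps, each of length less than $2\rho$. The endpoint was once a center and has not been removed. The weight of the removed center therefore moves by at most $2n\rho$.

A unit of mass moves at most once per arrival. Its moves, together with its assignment if its scale is retired, have total length at most
$$
2\rho+2n^2\rho\le R^*/(2n).
$$
Over at most $n$ points, these lengths have $\ell_z$ norm at most $R^*/2$.

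Minkowski's inequality and (6) now give $\mathcal T_z(\mu,\nu)\le(8h+13)\,\mathcal J_z(\mu,C)$. Taking the infimum over $C$ proves the accuracy claim.

**Memory.** At each level of a tower, at most one node of each length is open. Their values of $m$ sum to at most $2qK$, so they use $O(q^2K)$ points and counters. By (3), each level releases at most $qK$ points. Since $K=O(\Lambda^5Bk)$, a tower uses $O(\Lambda q^2K)=O(kB^3\Lambda^8)$ memory.

Only $O(\log n)$ scales satisfy $R^*/(8n^3)<R\le R^*$. The scales above $R^*$ contain at most $k$ points in total, all of which are centers. For these scales we store only the ordered lists of points, and we build a tower by replaying its list when $R^*$ reaches its scale. The numbers of points at the scales that are not retired suffice to update $R^*$. The total memory is $O(kB^3\Lambda^9)$.

**Time.** One arrival needs $O(|Y|)$ distance queries for its gap and assignment, and $O(\Lambda qKL)$ operations in its tower. Each point is replayed at most once. Each center is removed at most once, at cost $O(|Y|)$. All these quantities are at most $kB^3\,\mathrm{polylog}\,n$. ∎

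### A.5 Proof of Theorem 6

Let $|C|\le k$, and replace each center of $C$ by its nearest point in $\operatorname{supp}\nu$. This at most doubles the distance from any point of $\operatorname{supp}\nu$ to the set. Hence $\mathcal J_z(\nu,\hat C)\le2\alpha\,\mathcal J_z(\nu,C)$.

Applying (2) twice and then Theorem 5 gives
$$
\mathcal J_z(\mu,\hat C)\le\mathcal T_z(\mu,\nu)+2\alpha\{\mathcal T_z(\mu,\nu)+\mathcal J_z(\mu,C)\}\le3\alpha(8h+14)\,\mathcal J_z(\mu,C).
$$

Let $c_1kB^3\Lambda^9$ bound the memory, including the final reduction. Choose the largest power of two $B$ for which this bound is at most $S$. If $c$ is large enough, then $B\ge2\Lambda$.

By maximality, $S/k<8c_1B^3\Lambda^9\le8c_1B^{12}$. Thus $\log(S/k)=O(\log B)$, and so $h=O(\log(n/k)/\log(S/k))$. ∎

### A.6 Proof of Theorem 7

Use $n'=kN$ points, divided into groups $V_1,\dots,V_k$ of size $N$. The stream consists of $N$ rounds, each containing one point from every group.

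**Counting queries.** Two points can first be held together only when one of them is read. When a point of $V_i$ is read, every other held point of $V_i$ has been held since the start of the round. Each round therefore creates at most $S$ new pairs within groups. Over all passes, the algorithm can query at most $pSN\le Dn'$ distinct pairs within groups.

**The adversary.** Put $M=\lceil8D\ell^z\rceil$. The adversary keeps a graph $H$ of recorded edges, initially empty. A point is *open* if its degree in $H$ is less than $M$. Let $G$ consist of $H$ together with a clique on the open points of each group.

A new query $(x,y)$ is answered by $\min\{\ell,\operatorname{dist}_G(x,y)\}$. If the answer is less than $\ell$, a shortest path from $x$ to $y$ in $G$ is added to $H$. A repeated query receives its earlier answer. Queries between different groups always receive the answer $\ell$ and change nothing.

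A shortest path contains at most two open points, because the open points of a group form a clique. Each query thus adds at most one edge to $H$, and that edge joins open points. It follows that $G$ only loses edges, that all degrees in $H$ are at most $M$, and that the number of points that are not open is at most
$$
2Dn'/M\le n'/(4\ell^z).
$$

**The final metric.** Let $\hat C$ be the output. Let $Z$ be the set of points at distance less than $\ell$ from $\hat C$ in the final graph $H$. Then $|Z|\le kM^\ell$.

Since $\ell\le\log N\le D$ and $D\ge2$, we have $M\le D^{z+5}$ and $4\ell^z\le D^{z+2}$. Therefore
$$
4\ell^zM^\ell\le D^{(2z+7)\ell}\le N,
$$
which gives $|Z|\le n'/(4\ell^z)$.

Let $O_i$ be the set of open points of $V_i$ outside $Z$. Let $G^*$ consist of $H$ together with a clique on each $O_i$, and define the metric
$$
d(x,y)=\min\{\ell,\operatorname{dist}_{G^*}(x,y)\}.
$$
The graph $G^*$ contains every recorded path and is a subgraph of every earlier $G$. All answers therefore agree with $d$. Being deterministic, the algorithm returns $\hat C$ on this fixed instance.

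**The two costs.** A path in $G^*$ that starts in $\hat C$ uses only edges of $H$ until it first leaves $Z$. Every point outside $Z$ is therefore at distance $\ell$ from $\hat C$, and
$$
\mathcal J_z(\mu,\hat C)^z\ge\tfrac34\,n'\ell^z .
$$

For comparison, choose one center in each nonempty $O_i$. The points of $\bigcup_iO_i$ are within distance 1 of these centers. There are at most $n'/(2\ell^z)$ other points, each within distance $\ell$. Hence $\mathrm{opt}_z(\mu)^z\le\tfrac32\,n'$.

The ratio is at least $2^{-1/z}\ell\ge\ell/2$. ∎
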